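\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\newcommand{\dc}{\mathrm d^c}
\newcommand{\dA}{\mathrm dA}
\newcommand{\ii}{\mathrm i}
\newcommand{\oref}{\omega_{\mathrm{ref}}}
\newcommand{\ohat}{\widehat\omega}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
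\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Weil--Petersson volume for arbitrary cone angles]{Localization of Weil--Petersson volume for hyperbolic surfaces with arbitrary cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of hyperbolic surfaces of genus $g$ with $n$ cone points has finite Weil--Petersson volume for all positive cone angles, and we evaluate this volume. The answer is a sum over stable graphs of integrals of Mirzakhani's polynomials at imaginary arguments, with integer weights determined by a flow problem. Earlier evaluations require every angle to be at most $2\pi$; above this value the Weil--Petersson form is no longer positive. We bound the form from one side, show that its potential is asymptotic to the least energy of a flow on the dual graph, and localize the integral along the boundary strata of $\bM_{g,n}$. The same argument computes the pairing of every power of the form with the cohomology of $\bM_{g,n}$.
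\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine the Weil--Petersson volume of the moduli space of hyperbolic cone surfaces with no upper bound on the individual cone angles.

Fix $g\ge0$ and $n\ge1$ with $d=3g-3+n\ge1$, and let
$$
 \Delta_{g,n}=\Bigl\{\theta\in(0,\infty)^n:\ \sum_i\theta_i<2\pi(2g-2+n)\Bigr\}.
$$
The inequality is forced by the Gauss--Bonnet formula. McOwen \cite{McOwen} and Troyanov \cite{Troyanov} proved that, for $\theta\in\Delta_{g,n}$, every $(X,p_1,\dots,p_n)\in\cM_{g,n}$ has a unique conformal hyperbolic metric with a cone point of angle $\theta_i$ at $p_i$. Thus $\cM_{g,n}$ is also the moduli space of such metrics.

The holonomy of a cone metric is a representation into $\mathrm{PSL}(2,\R)$ with prescribed conjugacy classes at the punctures. The space of these representations carries Goldman's symplectic form \cite{Goldman,GHJW}. Its pullback to $\cM_{g,n}$ is the Weil--Petersson form $\omega_\theta$. When no angle lies in $2\pi\Z$, the holonomy map is a local diffeomorphism and $\omega_\theta$ is symplectic; see Luo \cite{Luo} and Mondello \cite{Mondello}.

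For geodesic boundaries of lengths $L_i$ in place of cone points, Mirzakhani \cite{Mirzakhani1,Mirzakhani2} showed that the volume is the polynomial
\begin{equation}\label{eq:mirzakhani}
 V_{g,n}(L)=\int_{\bM_{g,n}}\exp\Bigl(2\pi^2\kappa_1+\frac12\sum_iL_i^2\psi_i\Bigr).
\end{equation}
For angles at most $\pi$, the volume is $V_{g,n}(\ii\theta)$, by work of Tan, Wong, and Zhang \cite{TWZ} and of Do and Norbury \cite{DN}. For angles below $2\pi$, the form $\omega_\theta$ is K\"ahler \cite{TZ,ST}, and the volume is an intersection number on a Hassett compactification. It was evaluated by Anagnostou and Norbury \cite{AN}, Eberhardt and Turiaci \cite{ET}, and Anagnostou, Mullane, and Norbury \cite{AMN}. A recent survey of these volumes is \cite{CM}.

Once an angle exceeds $2\pi$, geodesic pants decompositions, positivity, and the Hassett compactification are all unavailable. To our knowledge, even convergence of the volume integral has been open in this range. We settle both its convergence and its value.

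\subsection{The volume formula}

We normalize $\omega_\theta$ by the pairing $2\tr$ on $\mathfrak{sl}(2,\R)$, which gives $\sum\dd\ell\wedge\dd\tau$ in Fenchel--Nielsen coordinates for smooth surfaces. All integrals carry the orbifold weights, so that $V_{1,1}(L)=(L^2+4\pi^2)/48$. The class $\kappa_1$ is the logarithmic one, and $\cM_{g,n}$ has its complex orientation. The volume is
$$
 \Vol_{g,n}(\theta)=\int_{\cM_{g,n}}\frac{|\omega_\theta^d|}{d!}.
$$

Let $\Gamma$ be a stable graph of type $(g,n)$ with edge set $E(\Gamma)$. A vertex $v$ has genus $g_v$ and valence $n_v$, counting legs and half-edges. For a set $U$ of vertices, let $\partial U$ be the set of edges with exactly one end in $U$, and put
$$
 A(U)=2\pi\sum_{v\in U}(2g_v-2+n_v)-\sum_{\text{legs $i$ on $U$}}\theta_i .
$$
This is the area that Gauss--Bonnet would assign to $U$ if its nodes were cusps. It can be negative.

\begin{defn}\label{def:weight}
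Let $x\in[0,\infty)^{E(\Gamma)}$. A subset $K\subset E(\Gamma)$ is \emph{feasible for $x$} if
$$
 A(U)+\sum_{e\in\partial U}x_e\ge0
 \qquad\text{for every vertex set $U$ with $\partial U\subset K$}.
$$
The weight of $\Gamma$ is the integer
$$
 m_\Gamma(\theta,x)=\sum_{K\text{ feasible for }x}(-1)^{|K|}.
$$
\end{defn}

If $x_e\ge\sum_i\theta_i$, adding or removing $e$ does not affect feasibility, and $m_\Gamma(\theta,x)=0$. Hence the integrals in
\begin{equation}\label{eq:W}
 \cW_{g,n}(\theta)=\sum_\Gamma\frac1{|\Aut\Gamma|}
 \int_{[0,\infty)^{E(\Gamma)}}m_\Gamma(\theta,x)
 \prod_vV_{g_v,n_v}(\ii\theta_v,\ii x_v)\prod_ex_e\,\dd x_e
\end{equation}
have bounded support. Here $\theta_v$ lists the angles of the legs at $v$, and $x_v$ has an entry $x_e$ for each half-edge of $e$ at $v$. The graph without edges contributes $V_{g,n}(\ii\theta)$.

\begin{thm}\label{thm:volume}
For every $\theta\in\Delta_{g,n}$, the Weil--Petersson volume is finite and
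\begin{equation}\label{eq:volume}
 \Vol_{g,n}(\theta)=(-1)^{k}\,\cW_{g,n}(\theta),
 \qquad k=\sum_i\Bigl\lfloor\frac{\theta_i}{2\pi}\Bigr\rfloor .
\end{equation}
It vanishes exactly when some $\theta_i$ lies in $2\pi\Z$. In all other cases $\omega_\theta$ is pseudo-K\"ahler of signature $(d-k,k)$.
\end{thm}

\subsection{Powers of the Weil--Petersson form}

The volume is the top-degree case of a formula in all degrees. Write $\bM_\Gamma=\prod_v\bM_{g_v,n_v}$, and let $\psi_e,\psi_e'$ be the cotangent classes at the two branches of $e$. Pullbacks under the gluing map $\bM_\Gamma\to\bM_{g,n}$ are left implicit.

\begin{thm}\label{thm:classes}
Let $\theta\in\Delta_{g,n}$, and let $\zeta$ be a smooth closed form of type $(p,p)$ on $\bM_{g,n}$. Then $\zeta\wedge\omega_\theta^{d-p}$ is absolutely integrable on $\cM_{g,n}$, and
\begin{multline*}
 \int_{\cM_{g,n}}\zeta\wedge e^{\omega_\theta}
 =\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{[0,\infty)^{E(\Gamma)}}m_\Gamma(\theta,x)\\
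 \times\left(\int_{\bM_\Gamma}[\zeta]\,
 \exp\Bigl(2\pi^2\kappa_1-\frac12\sum_i\theta_i^2\psi_i-\frac12\sum_ex_e^2(\psi_e+\psi_e')\Bigr)\right)
 \prod_ex_e\,\dd x_e .
\end{multline*}
\end{thm}

\subsection*{Relation to volumes of flat surfaces}

The closest earlier work on large angles is due to Sauvaget \cite{Sauvaget}. He proposed a definition of the volume for all angles, as a limit of Masur--Veech volumes of spaces of multi-differentials, and recovered Mirzakhani's recursion from its properties. That definition replaces the symplectic integral by an algebraic one. Our theorems concern the symplectic integral itself. We expect \eqref{eq:W} to agree with his function after normalization, but we do not prove this comparison. We also do not treat cusps.

\subsection*{Localization of an indefinite form}

The method comes from Cao's evaluation of the weighted Goldman volume of the $\mathrm{SL}(3,\R)$-Hitchin moduli space \cite{Cao}. There too the Goldman form is indefinite and the moduli space is noncompact. Cao bounds the positive part of the form by the $L^2$ norm of a Beltrami differential. He then subtracts the form from a K\"ahler form to obtain a semipositive one, and uses estimates of Chern--Levine--Nirenberg type \cite{CLN} to justify a localization formula. We follow this scheme, which needs no pointwise control of the negative part.

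In \cite{Cao} the potential grows logarithmically in the neck lengths, and the boundary contributes nothing. In our case it grows linearly, and its leading term is a nonlinear function of the lengths. We therefore localize with respect to the rotations of the plumbing parameters, whose fixed loci are the boundary strata. The weight $m_\Gamma$ is the density of a signed Duistermaat--Heckman measure \cite{DH} for these rotations.

Corrections to Chern--Weil theory caused by such nonlinear singularities were found by Burgos Gil, Kramer, and K\"uhn \cite{BKK}, and were developed for plurisubharmonic metrics in \cite{BBHJ}. Integrals over convex regions similar to ours appear in Aluffi's formula for Segre classes \cite{Aluffi}. We prove the version needed here directly.

\subsection*{Dependence on the angles}

\begin{cor}\label{cor:piecewise}
The function $\Vol_{g,n}$ is continuous on $\Delta_{g,n}$. On each cell of a finite polyhedral subdivision it is a polynomial in $\theta_1,\dots,\theta_n,\pi$ with rational coefficients, homogeneous of degree $2d$.
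\end{cor}

\begin{cor}\label{cor:onepoint}
For $g\ge2$ and $2\pi\le\theta\le4\pi$,
$$
 \Vol_{g,1}(\theta)=\frac12\iint_{\substack{x,y\ge0\\x+y\le\theta-2\pi}}
 \Bigl(V_{g-1,2}(\ii x,\ii y)+\sum_{h=1}^{g-1}V_{h,1}(\ii x)V_{g-h,1}(\ii y)\Bigr)xy\,\dd x\,\dd y
 -V_{g,1}(\ii\theta).
$$
\end{cor}

\subsection*{Organization of the paper}

Section~\ref{sec:cone} computes $\omega_\theta$, its potential, and its signature. Section~\ref{sec:flows} studies the flow problem and constructs model potentials. Section~\ref{sec:plumbing} contains the two estimates near stable curves. The localization argument and the proofs of both theorems are in Section~\ref{sec:localization}. Section~\ref{sec:examples} gives examples and proves the corollaries.

\section{Cone metrics and the Goldman form}\label{sec:cone}

We express $\omega_\theta$ through the variation of the cone metric. This yields an upper bound, a potential, and the signature.

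\subsection{Geometric data}

Put
$$
 a_i=\frac{\theta_i}{2\pi},\qquad
 \varepsilon=2g-2+n-\sum_ia_i>0,\qquad
 \ohat=\frac{\omega_\theta}{2\pi^2},\qquad
 \dc=\frac{\ii}{4\pi}(\bar\partial-\partial).
$$
The complex structure of $\cM_{g,n}$ is denoted by $I$. At a cone point of angle $2\pi a$ there is a centered holomorphic coordinate $w$ in which the metric $h$ is
\begin{equation}\label{eq:model}
 \frac{4a^2|w|^{2a-2}}{(1-|w|^{2a})^2}\,|\dd w|^2 .
\end{equation}
Thus $w^a$ is a developing map to the disk. The total area is $2\pi\varepsilon$.

Let $\pi\colon\overline{\mathcal C}\to\bM_{g,n}$ be the universal curve, with relative dualizing sheaf $\omega_\pi$ and marked sections $D_i$. Fix smooth Hermitian metrics on $\omega_\pi$ and on each $\mathcal O(D_i)$, and let $\sigma_i$ be the canonical section of $\mathcal O(D_i)$. These choices give a smooth Chern form and a family of measures on the fibers,
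$$
 \Omega_0=c_1(\omega_\pi)+\sum_i(1-a_i)\,c_1(\mathcal O(D_i)),
 \qquad
 \lambda_0=\frac{\ii\,\dd z\wedge\dd\bar z}{\|\dd z\|^2}\prod_i\|\sigma_i\|^{2a_i-2},
$$
where $z$ is a relative holomorphic coordinate. Write the area form of $h$ as $\dA=2\pi e^u\lambda_0$. On each smooth fiber, $u$ is continuous and
\begin{equation}\label{eq:liouville}
 \Omega_0+\dd\dc u=e^u\lambda_0 .
\end{equation}
If $h=e^\varphi|\dd z|^2$, this reads $\varphi_{z\bar z}=e^\varphi/2$ away from the markings.

\begin{lem}\label{lem:regularity}
Consider a holomorphic family of smooth pointed curves over a small ball with coordinate $t$. Choose a centered relative holomorphic coordinate $z$ at each marking, and a smooth trivialization preserving these coordinates. Then $t\mapsto u_t$ is smooth with values in $W^{2,r}$ for some $r>1$, and $u$ is smooth away from the markings. The coordinate in \eqref{eq:model} can be chosen as $w=z\,w_1(z,t)$, where $w_1$ is smooth, nowhere zero, and holomorphic in $z$.
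\end{lem}

\begin{proof}
Choose $r>1$ with $r(1-a_i)<1$ for every $i$. The density of $\lambda_0$ then depends smoothly on $t$ in $L^r$. Since $W^{2,r}\subset C^0\cap W^{1,2}$, the difference of the two sides of \eqref{eq:liouville} is a smooth map of $t$ and $u\in W^{2,r}$ into $L^r$. Its linearization in $u$ is $\dd\dc-e^u\lambda_0$. This operator has index zero, and it is injective by integration by parts. The implicit function theorem and uniqueness of the metric give the first assertion. Elliptic regularity gives the second.

On a small circle $|z|=r_0$, a developing map can now be chosen smoothly in $t$. The image of the cone point is also smooth in $t$. Indeed, it is the fixed point of the local monodromy if $a\notin\Z$, and it is a Cauchy integral over the circle if $a\in\Z$. Move this point to the center of the disk and take the $a$-th root of the developing map. This defines $w$ smoothly on the circle, and Cauchy's formula gives smooth dependence inside it.
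\end{proof}

\subsection{Variation of the holonomy}

Let $X^\circ=X\setminus\{p_1,\dots,p_n\}$. Splitting an infinitesimal isometry into translation and rotation identifies the flat adjoint bundle $(\ad,D)$ with $TX^\circ\oplus\R$. The pairing $2\tr$ becomes
$$
 \langle(Y,c),(Y',c')\rangle=h(Y,Y')-cc'.
$$
We measure sizes with the positive form $h(Y,Y)+c^2$. The sign of the second summand is chosen so that the Levi-Civita connection form has differential $\dA$.

Parabolic cohomology is the image of $H^1_c(X^\circ,\ad)$ in $H^1(X^\circ,\ad)$. The Goldman form on it is $\int\langle\alpha\wedge\alpha'\rangle$, where at least one representative has compact support. It is nondegenerate by Poincar\'e duality. We call a closed $\ad$-valued one-form \emph{moderate} if it is square integrable and, near every marking, equals $Ds$ for a bounded section $s$.

\begin{lem}\label{lem:cup}
Moderate forms $\alpha,\alpha'$ represent parabolic classes, and their Goldman pairing is $\int_X\langle\alpha\wedge\alpha'\rangle$.
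\end{lem}

\begin{proof}
Cutting off the local primitives gives a bounded section $s$ such that $\alpha-Ds$ has compact support. Points have zero capacity, so there are compactly supported functions $0\le\chi_j\le1$ on $X^\circ$ with $\chi_j\to1$ and $\|\dd\chi_j\|_{L^2}\to0$. By Stokes' theorem,
$$
 \Bigl|\int\chi_j\langle Ds\wedge\alpha'\rangle\Bigr|
 \le\|s\|_\infty\|\dd\chi_j\|_{L^2}\|\alpha'\|_{L^2}\longrightarrow0.
$$
Since $Ds$ is square integrable, $\int\langle Ds\wedge\alpha'\rangle=0$.
\end{proof}

Let $\tau$ be a real tangent vector to $\cM_{g,n}$. Write it as $\partial_t+\partial_{\bar t}$ on a holomorphic disk. A \emph{regular lift} is a smooth $(1,0)$ vector field $\xi=\partial_t+v\,\partial_z$ on the family over the disk that is holomorphic near the marked sections and tangent to them. Near a marking we may choose $z$ so that $\xi=\partial_t$. Set
$$
 \nu=v_{\bar z},\qquad
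 \diver\xi=\xi(\varphi)+v_z,\qquad
 \beta=\varphi_{t\bar z}+v\,\varphi_{z\bar z}.
$$
Then $\nu$ represents the Kodaira--Spencer class of $\tau$. Every smooth representative that vanishes near the markings arises from a regular lift. Differentiating $\varphi_{z\bar z}=e^\varphi/2$ gives
\begin{equation}\label{eq:divbeta}
 \beta_z=\varphi_{z\bar z}\,\diver\xi .
\end{equation}

\begin{prop}\label{prop:goldman}
The derivative of the holonomy along $\tau$ is represented by the moderate form
\begin{equation}\label{eq:cocycle}
 \alpha_\xi=\Bigl(\bigl((\diver\xi)\,\dd z+\nu\,\dd\bar z\bigr)\otimes\partial_z,\ \
 \ii\beta\,\dd\bar z-\ii\bar\beta\,\dd z\Bigr).
\end{equation}
The form $\omega_\theta$ has type $(1,1)$, and
\begin{equation}\label{eq:hermitian}
 \omega_\theta(\tau,I\tau)
 =2\int_X\bigl(|\nu|^2-|\diver\xi|^2\bigr)\dA-2\int_X|\beta|^2\,\ii\,\dd z\wedge\dd\bar z .
\end{equation}
\end{prop}

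\begin{proof}
On the unit tangent bundle of $X^\circ$, the flat connection form consists of the solder form and the Levi-Civita form. Lift $\xi+\bar\xi$ to the vertical unit tangent bundle of the family, horizontally for the Chern connection of $h$. The Lie derivative of the flat connection form along this lift represents the derivative of the holonomy.

Extend the solder form to the family as $(\dd z-v\,\dd t)\otimes\partial_z$, which annihilates $\xi+\bar\xi$. Its covariant differential is
$$
 \bigl(\partial\varphi\wedge(\dd z-v\,\dd t)-\dd v\wedge\dd t\bigr)\otimes\partial_z .
$$
The Levi-Civita form extends as the Chern connection form, whose differential is $\ii\partial\bar\partial\varphi$. Contracting these two differentials with $\xi+\bar\xi$ and restricting to the fiber gives \eqref{eq:cocycle}. This form is square integrable by Lemma~\ref{lem:regularity}.

Near a marking take $\xi=\partial_t$. The derivative of $w^a$ maps the vertical unit tangent bundle to that of the hyperbolic disk, which is $\mathrm{PSL}(2,\R)$. The monodromy of this map does not depend on $t$. The Maurer--Cartan form therefore pulls back to a flat connection on the family that extends the connections on the fibers. By Cartan's formula, $\alpha_\xi=Ds_i$, where $s_i$ is the value of this connection form on the lifted field. The $t$- and $\bar t$-derivatives of $w^a$, $\log\partial_z(w^a)$, and $\varphi$ are bounded by Lemma~\ref{lem:regularity}. Hence $s_i$ is bounded and $\alpha_\xi$ is moderate. The translation part of $s_i$ is
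\begin{equation}\label{eq:translation}
 \frac{w_t+w_{\bar t}}{w_z}\,\partial_z,
\end{equation}
a holomorphic field vanishing at the marking.

Replacing $\tau$ by $I\tau$ multiplies $\nu$, $\diver\xi$, and $\beta$ by $\ii$. Substituting \eqref{eq:cocycle} into Lemma~\ref{lem:cup} now shows that $\omega_\theta$ is $I$-invariant and gives \eqref{eq:hermitian}.
\end{proof}

\subsection{A potential}

For angles below $2\pi$, potentials and fiber integral formulas for $\omega_\theta$ are given in \cite{TZ,ST}. The following proof applies to all angles.

\begin{prop}\label{prop:potential}
There is a smooth closed real $(1,1)$-form $\Xi$ on $\bM_{g,n}$, representing $\kappa_1-\sum_ia_i^2\psi_i$, such that
$$
 \ohat=\Xi+\dd\dc f,\qquad f=f_0+f_1,\qquad
 f_1=\int_Xu\,(2\Omega_0+\dd\dc u).
$$
The functions $f_0,f_1$ are smooth on $\cM_{g,n}$, and $f_0$ is bounded.
\end{prop}

\begin{proof}
Away from the markings, the form $\Omega=\Omega_0+\dd\dc u$ on the total space equals $\dd\dc\varphi$. We first show that $\ohat=\pi_*\Omega^2$. Both sides have type $(1,1)$, so we may work over a disk. Write $\varphi_{\xi\bar\xi}$ for the complex Hessian of $\varphi$ evaluated on a regular lift. In the frame $\xi,\partial_z$, this Hessian has determinant $\varphi_{\xi\bar\xi}\varphi_{z\bar z}-|\beta|^2$. Thus
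\begin{equation}\label{eq:fiberintegral}
 2\pi^2(\pi_*\Omega^2)(\tau,I\tau)
 =2\int_X\varphi_{\xi\bar\xi}\,\dA-2\int_X|\beta|^2\,\ii\,\dd z\wedge\dd\bar z .
\end{equation}
The total area is constant. Applying $\partial_t$ and then $\partial_{\bar t}$ to it gives
$$
 \int_X\bigl(\bar\xi(\diver\xi)+|\diver\xi|^2\bigr)\dA=0 .
$$
Put $y=\bar\xi(v)$. Direct differentiation gives
$$
 \bar\xi(\diver\xi)=\varphi_{\xi\bar\xi}+(y\varphi_z+y_z)-|\nu|^2 .
$$
The middle term is the divergence of $y\,\partial_z$. This field is the $(1,0)$ part of $[\bar\xi,\xi]$, so it is globally defined and vanishes near the markings. Its divergence integrates to zero, and therefore
$$
 \int_X\varphi_{\xi\bar\xi}\,\dA=\int_X\bigl(|\nu|^2-|\diver\xi|^2\bigr)\dA .
$$
Comparing \eqref{eq:fiberintegral} with \eqref{eq:hermitian} proves $\ohat=\pi_*\Omega^2$.

If $u$ were smooth, Stokes' theorem would give $\pi_*\Omega^2=\pi_*\Omega_0^2+\dd\dc f_1$. Mollifying in $z$ near the markings approximates $u$ by smooth functions in $W^{2,r}$, together with all $t$-derivatives. Since $W^{2,r}\subset C^0\cap W^{1,2}$, the products $u\,u_{z\bar z}$, $u_{t\bar t}u_{z\bar z}$, and $|u_{t\bar z}|^2$ converge in $L^1$. The identity passes to the limit.

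Finally, $\pi_*\Omega_0^2$ is a real linear combination of Chern forms of Deligne pairings of smooth Hermitian line bundles. For a flat projective family, the metric on such a pairing is continuous across the singular fibers \cite{Moriwaki}. Comparing it with a smooth metric gives $\pi_*\Omega_0^2=\Xi+\dd\dc f_0$ with $f_0$ continuous on $\bM_{g,n}$. The bundle $\omega_\pi(\sum D_i)$ is trivial along each $D_i$, and $\pi_*D_i^2=-\psi_i$. Hence $[\Xi]=\kappa_1-\sum a_i^2\psi_i$.
\end{proof}

\subsection{The signature}

Nondegeneracy is known from \cite{Luo,Mondello}, and we include a short proof. To find the positive directions we use the horizontal lifts of Schumacher \cite{Schumacher}.

\begin{prop}\label{prop:signature}
If some $a_i$ is an integer, then $\omega_\theta^d=0$. Otherwise the Hermitian form \eqref{eq:hermitian} is nondegenerate of signature $(d-k,k)$, where $k=\sum_i\lfloor a_i\rfloor$.
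\end{prop}

\begin{proof}
The bundle $\ad$ has no nonzero parallel section. Indeed, the rotation part $c$ of such a section is bounded and satisfies $\diver\nabla c=2c$. Then $c^2$ is bounded and subharmonic on $X^\circ$, hence constant, which forces $c=0$. A Killing field of the hyperbolic plane with vanishing rotation part is zero. By the Euler characteristic formula, parabolic cohomology therefore has real dimension $6g-6+2n'$, where $n'$ counts the nonintegral $a_i$. If $n'<n$, the rank of $\omega_\theta$ is less than $2d$.

Suppose that $n'=n$ and that $\alpha_\xi=Ds$. Near $p_i$, the section $s-s_i$ is parallel and single-valued, so it is an infinitesimal rotation about the cone point. By \eqref{eq:translation}, the translation part $Y$ of $s$ extends smoothly and vanishes at the markings. By \eqref{eq:cocycle}, $\bar\partial Y=\nu$, so $\tau=0$. The derivative of the holonomy is thus an isomorphism onto parabolic cohomology, and $\omega_\theta$ is nondegenerate.

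For a vertical field $Y$ on $X^\circ$, the form $\alpha_\xi+D(Y,0)$ is given by \eqref{eq:cocycle} with $\xi+Y$ in place of $\xi$. Suppose that, for some $\varrho>0$, we have $|Y|_h=O(|z|^\varrho)$ at the markings, with covariant $z$- and $\bar z$-derivatives $O(|z|^{\varrho-1})$. Then this form is moderate, and \eqref{eq:hermitian} holds for $\xi+Y$. We apply this twice.

First, consider the kernel of
$$
 H^1\Bigl(X,TX\bigl(-\textstyle\sum_ip_i\bigr)\Bigr)\longrightarrow
 H^1\Bigl(X,TX\bigl(\textstyle\sum_i(\lfloor a_i\rfloor-1)p_i\bigr)\Bigr).
$$
The second line bundle has negative degree, so the kernel has dimension $k$. For $\tau$ in the kernel, $\nu=-\bar\partial Y$ for a smooth section $Y$ of that bundle. The field $Y$ is meromorphic near $p_i$ and satisfies the growth condition there with $\varrho=a_i-\lfloor a_i\rfloor$. The lift $\xi+Y$ has $\nu=0$, so \eqref{eq:hermitian} is nonpositive on this kernel.

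Second, choose regular lifts that depend linearly on $\tau$ and are coordinate fields near the markings. By \eqref{eq:model} and Lemma~\ref{lem:regularity}, near $p_i$ we have
$$
 \beta=b_i(\bar z)-2\,\partial_{\bar z}\partial_t\log(1-|w|^{2a_i}),
$$
where $b_i$ is a convergent power series depending complex linearly on $\tau$. The last term is $O(|z|^{2a_i-1})$, with gradient $O(|z|^{2a_i-2})$. Require each $b_i$ to vanish to order at least $\lfloor a_i\rfloor$. This defines a subspace of codimension at most $k$. On it, the field $Y=-2e^{-\varphi}\beta\,\partial_z$ satisfies the growth condition at $p_i$ with $\varrho=\min\{a_i,\lfloor a_i\rfloor+1-a_i\}$. The lift $\xi+Y$ has $\beta=0$, and its divergence vanishes by \eqref{eq:divbeta}. So \eqref{eq:hermitian} is nonnegative on this subspace.

A nondegenerate Hermitian form with these two subspaces has exactly $k$ negative eigenvalues.
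\end{proof}

\section{Flows on stable graphs}\label{sec:flows}

We introduce the function that describes the growth of $f$ near a stable curve. We then modify it by a bounded function, so that its gradient pushes a signed measure forward to the weight $m_\Gamma$.

\subsection{The least energy of a flow}

Let $\Gamma$ be a stable graph, write $E=E(\Gamma)$, and orient each edge $e$ from $e^-$ to $e^+$. Put $\varepsilon_v=A(\{v\})/2\pi$. This is the integral of $\Omega_0$ over the component $v$ of a stable curve with graph $\Gamma$, and $\sum_v\varepsilon_v=\varepsilon$. For $s\in\R^E$, let
$$
 (\partial s)_v=\sum_{e^+=v}s_e-\sum_{e^-=v}s_e .
$$
We call $s$ an \emph{admissible flow} if $\varepsilon_v+(\partial s)_v\ge0$ for all $v$. With $M=(\sum_ia_i)^2$, define
\begin{align*}
 \cE_\Gamma(\ell)&=\inf\Bigl\{\sum_e\ell_es_e^2:\ s\text{ admissible}\Bigr\},\qquad\ell\in[0,\infty)^E,\\
 Q_\Gamma&=\bigl\{\mu\in[0,M]^E:\ \text{some admissible $s$ has $s_e^2\le\mu_e$ for all $e$}\bigr\}.
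\end{align*}
For $K\subset E$, let $\Gamma_K$ be the stable graph obtained by contracting the edges outside $K$. We write $\mu_K$ for the restriction of $\mu$ to $K$.

\begin{lem}\label{lem:flows}
The set $Q_\Gamma$ is nonempty, compact, and convex, and it is stable under increasing coordinates within $[0,M]^E$. Moreover:
\begin{enumerate}
\item For $\mu\in[0,M]^E$, we have $\mu_K\in Q_{\Gamma_K}$ if and only if $K$ is feasible for $x=2\pi\sqrt\mu$, if and only if $(\mu_K,M,\dots,M)\in Q_\Gamma$.
\item $\cE_\Gamma(\ell)=\min_{\mu\in Q_\Gamma}\mu\cdot\ell$. In particular, $\cE_\Gamma$ is Lipschitz, and its restriction to the face $[0,\infty)^K$ is $\cE_{\Gamma_K}$.
\item If all $\ell_e>0$, then
$$
 \cE_\Gamma(\ell)=\max_{b_v\le0}\Bigl(2\sum_v\varepsilon_vb_v-\sum_e\frac{(b_{e^+}-b_{e^-})^2}{\ell_e}\Bigr).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Compactness, convexity, and monotonicity follow from the definition. Gale's theorem \cite{Gale} states that an admissible flow with $|s_e|\le c_e$ exists if and only if
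$$
 \sum_{v\in U}\varepsilon_v+\sum_{e\in\partial U}c_e\ge0\qquad\text{for every vertex set }U.
$$
This inequality holds automatically when $\partial U$ is empty, or when $c_e\ge\sqrt M$ for some $e\in\partial U$. Hence $(M,\dots,M)\in Q_\Gamma$. Vertex sets of $\Gamma_K$ correspond to the sets $U$ with $\partial U\subset K$, and contraction preserves $A(U)$. This proves (1). It also shows that replacing $c_e$ by $\min\{c_e,\sqrt M\}$ preserves the existence of an admissible flow, which proves (2).

Statement (3) is duality for a feasible convex quadratic program. The Lagrangian is
$$
 \sum_e\ell_es_e^2+2\sum_vb_v\bigl(\varepsilon_v+(\partial s)_v\bigr),\qquad b_v\le0,
$$
and its minimum over $s\in\R^E$ is the displayed expression.
\end{proof}

\subsection{Model potentials}

Let $\Psi\colon\R\to\R$ be the convex function with $\Psi(0)=0$ whose derivative is $-M$ for $y\le0$, is $y-M$ for $0\le y\le M$, and is $0$ for $y\ge M$. For $y\in\R^E$, set
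$$
 G^-_\Gamma(y)=\min_{\mu\in Q_\Gamma}\sum_e\Bigl(\mu_ey_e+\frac{(2M-\mu_e)^2-M^2}2\Bigr),
 \qquad
 G^+_\Gamma(y)=\sum_e\Psi(y_e),
 \qquad
 G_\Gamma=G_\Gamma^-+G_\Gamma^+ .
$$
The function $G_\Gamma^+$ is convex and $G_\Gamma^-$ is concave. The gradient of $G^-_\Gamma$ is the unique minimizer, namely the point of $Q_\Gamma$ nearest to $(2M-y_e)_e$. Both functions therefore have bounded Lipschitz gradients. By Lemma~\ref{lem:flows}(2),
\begin{equation}\label{eq:GE}
 |G_\Gamma-\cE_\Gamma|\le C\qquad\text{on }[0,\infty)^E .
\end{equation}
If $y_e\le M$, the minimizer has $\mu_e=M$, by the monotonicity of $Q_\Gamma$. Lemma~\ref{lem:flows}(1) then gives
\begin{equation}\label{eq:faces}
 G^-_\Gamma(y)=G^-_{\Gamma_K}(y_K)+M\sum_{e\notin K}y_e
 \qquad\text{whenever $y_e\le M$ for all $e\notin K$}.
\end{equation}

\begin{prop}\label{prop:DH}
The function $\det\Hess G_\Gamma$ vanishes almost everywhere on $[0,\infty)^E\setminus[0,2M]^E$. For every continuous function $\Phi$,
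$$
 \int_{[0,\infty)^E}\Phi(\nabla G_\Gamma)\,\det\Hess G_\Gamma\,\dd y
 =\int_{[0,M]^E}m_\Gamma(\theta,2\pi\sqrt\mu)\,\Phi(\mu)\,\dd\mu .
$$
\end{prop}

\begin{proof}
Consider the part of the orthant where $y_e>M$ exactly for $e\in K$, and put $\mu=\nabla G_\Gamma(y)$. By \eqref{eq:faces}, $\mu_e=y_e$ for $e\notin K$, and $\mu_K$ is the point of $Q_{\Gamma_K}$ nearest to $y^*=(2M-y_e)_{e\in K}$. The point $y^*$ ranges over $(-\infty,M)^K$.

If $y^*\notin Q_{\Gamma_K}$, the nearest point is constant along a ray through $y^*$, so the Jacobian vanishes wherever it exists. If $y^*$ is interior to $Q_{\Gamma_K}$, then $\mu_K=y^*$ and the Jacobian is $(-1)^{|K|}$. The boundary of a convex set has measure zero. Hence this part of the orthant contributes
$$
 (-1)^{|K|}\int_{\{\mu\in[0,M]^E:\ \mu_K\in Q_{\Gamma_K}\}}\Phi(\mu)\,\dd\mu .
$$
Summing over $K$ and using Lemma~\ref{lem:flows}(1) completes the proof.
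\end{proof}

We also need smooth versions. For $0<\delta<1$, choose a smooth probability density on $[0,\delta]$ by rescaling a fixed one. Convolve $G_\Gamma^\pm$ with this density in each variable, and subtract the value at the origin. Denote the results by $G_\Gamma^{\pm,\delta}$ and their sum by $G_\Gamma^\delta$.

Convexity, concavity, the bounds on first and second derivatives, and \eqref{eq:GE} persist, uniformly in $\delta$. Convolution only samples smaller values of each coordinate. By \eqref{eq:faces}, the restriction of $G_\Gamma^{\pm,\delta}$ to the face $[0,\infty)^K$ is therefore $G_{\Gamma_K}^{\pm,\delta}$, and
\begin{equation}\label{eq:normal}
 \frac{\partial G^\delta_\Gamma}{\partial y_e}=0\qquad\text{on }\{y_e=0\}.
\end{equation}

\section{Estimates near stable curves}\label{sec:plumbing}

We prove that $\ohat$ is bounded above by a form of Poincar\'e growth, and that $f$ differs from $\cE_\Gamma$ by a logarithmic error. Constants may depend on $g$, $n$, and $\theta$. They do not depend on the relative rates at which the nodes form.

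\subsection{Plumbing coordinates}

A stable curve with graph $\Gamma$ has an orbifold chart in $\bM_{g,n}$ that is a polydisk, with one coordinate $t_e$ for each edge and boundary divisor $\prod_et_e=0$; see \cite{ACG}. We may assume that the uniformizing group permutes the functions $|t_e|$. Near the node $e$ the universal curve is $z_ez'_e=t_e$. We arrange that this description holds in a neighborhood of the closed neck $|z_e|,|z_e'|\le1$, away from the markings. The complement of the necks is a smoothly trivial family of compact surfaces $S_v$. Put
$$
 \ell_e=-\log|t_e|^2 .
$$
All estimates are made on relatively compact subcharts where $\ell_e\ge1$.

To make these functions global, choose finitely many charts and a subordinate partition of unity $\rho_\alpha$. Let $\Lambda\ge0$ be a smooth function on $(0,\infty)$ that equals $-\log r^2$ near $r=0$ and vanishes for $r\ge r_0$. For a simple closed curve $\gamma$ on $X^\circ$, put
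$$
 h_\gamma=\sum_\alpha\rho_\alpha\,\Lambda(|t^\alpha_\gamma|),
$$
where the sum runs over the charts in which $\gamma$ is the core of a neck. If $r_0$ is small, each curve with $h_\gamma\ne0$ is the core of an annulus of large modulus, so these curves are pairwise disjoint.

Near any point of $\bM_{g,n}$, the nonzero functions $h_\gamma$ are thus indexed by the edges of one stable graph. Plumbing parameters of the same node in two charts differ by a unit. Hence $h_\gamma-\ell_e$ is smooth if $\gamma$ is pinched to the node $e$ at that point, and $h_\gamma$ is smooth if $\gamma$ is not pinched. In both cases $\dd\dc h_\gamma$ extends smoothly over the boundary.

The sum $H=\sum_\gamma h_\gamma$ is a proper nonnegative function on $\cM_{g,n}$, and $\dd\dc H$ extends smoothly to $\bM_{g,n}$. Fix a K\"ahler form $\oref$ on the projective orbifold $\bM_{g,n}$. For a large constant $C_0$,
\begin{equation}\label{eq:P0}
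 P_0:=C_0\,\oref-\dd\dc\sum_\gamma\log(1+h_\gamma)
 \ \ge\ \oref+\sum_\gamma\frac{\dd h_\gamma\wedge\dc h_\gamma}{(1+h_\gamma)^2}.
\end{equation}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
There is a constant $C$ such that $\ohat\le CP_0$ on $\cM_{g,n}$.
\end{prop}

\begin{proof}
By \eqref{eq:hermitian},
$$
 \omega_\theta(\tau,I\tau)\le2\int_X|\nu|^2\,\dA\le4\pi\varepsilon\,\|\nu\|_\infty^2
$$
for every smooth representative $\nu$ of $\tau$ that vanishes near the markings. Any bounded Beltrami differential is an almost everywhere limit of such differentials with no larger supremum norm, and their classes converge. Hence $\omega_\theta(\tau,I\tau)\le4\pi\varepsilon\|\tau\|_T^2$, where $\|\cdot\|_T$ is the Teichm\"uller norm.

The Teichm\"uller metric is the Kobayashi metric of Teichm\"uller space \cite{Royden}, \cite[Chapter~7]{Gardiner}. The universal cover of the interior of a chart is a product of disks and maps holomorphically to Teichm\"uller space. On a smaller chart, $\|\tau\|_T^2$ is therefore at most a constant multiple of
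$$
 \oref(\tau,I\tau)+\sum_e\frac{|\dd t_e(\tau)|^2}{|t_e|^2\ell_e^2}.
$$
By \eqref{eq:P0}, this is at most $CP_0(\tau,I\tau)$.
\end{proof}

\subsection{Asymptotics of the potential}

\begin{prop}\label{prop:asymptotics}
In a chart centered at a stable curve with graph $\Gamma$,
$$
 |f-\cE_\Gamma(\ell)|\le C\log(2+H).
$$
\end{prop}

\begin{proof}
Since $f_0$ is bounded, it suffices to treat $f_1$. On $C^0\cap W^{1,2}(X)$, consider the concave functional
$$
 J(\phi)=2\int_X\phi\,\Omega_0-\int_X\dd\phi\wedge\dc\phi-2\int_Xe^\phi\lambda_0 .
$$
By \eqref{eq:liouville}, $u$ is a critical point. Hence $f_1=\max J+2\varepsilon$.

Changing the reference metrics replaces $(\Omega_0,\lambda_0)$ by $(\Omega_0+\dd\dc\phi_0,\,e^{\phi_0}\lambda_0)$, with $\phi_0$ smooth on the total space. This changes $\max J$ by $-\int_X\phi_0(2\Omega_0+\dd\dc\phi_0)$, which is bounded because the fibers have bounded volume. We may therefore assume that the holomorphic frames $\dd z_e/z_e$ and $\sigma_i$ have unit length on the necks.

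Then $\Omega_0$ vanishes on the necks. Its integral over $S_v$ is a fixed combination of relative Chern numbers, so it is constant over the chart and equals $\varepsilon_v$. We also have $\int_X\lambda_0\le C(2+H)$. Finally, suppose that the means of a function on the two boundary circles of the neck $e$ differ by $\Delta_e$. Its Dirichlet integral $\int\dd\phi\wedge\dc\phi$ on that neck is then at least $\Delta_e^2/\ell_e$, with equality for affine functions of $\log|z_e|$.

For the lower bound, let $(b_v)$ attain the maximum in Lemma~\ref{lem:flows}(3). Let $\phi$ equal $b_v-\log(2+H)$ on $S_v$, and extend it affinely in $\log|z_e|$ over the necks. Since $b_v\le0$, we have $\int e^\phi\lambda_0\le C$. Thus
$$
 J(\phi)\ge\cE_\Gamma(\ell)-2\varepsilon\log(2+H)-C .
$$

For the upper bound, let $\phi$ be arbitrary. Fix a smooth probability measure on each $S_v$, supported away from the markings, and let $b_v$ be the corresponding mean of $\phi$. Let $\mathcal D$ be the Dirichlet integral of $\phi$ over $\bigcup_vS_v$. By the Poincar\'e and trace inequalities,
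$$
 \Bigl|\int_{S_v}\phi\,\Omega_0-\varepsilon_vb_v\Bigr|\le C\sqrt{\mathcal D},
 \qquad
 |\Delta_e-(b_{e^+}-b_{e^-})|\le C\sqrt{\mathcal D}.
$$
Jensen's inequality gives $\int e^\phi\lambda_0\ge c\sum_ve^{b_v}$ with $c>0$. By Lemma~\ref{lem:flows}(2), some admissible flow $s$ with $s_e^2\le M$ attains $\cE_\Gamma(\ell)$. Using $-\Delta_e^2/\ell_e\le\ell_es_e^2+2s_e\Delta_e$, we obtain
$$
 J(\phi)\le\cE_\Gamma(\ell)
 +2\sum_v\Bigl(\bigl(\varepsilon_v+(\partial s)_v\bigr)b_v-ce^{b_v}\Bigr)
 +C\sqrt{\mathcal D}-\mathcal D .
$$
The numbers $\varepsilon_v+(\partial s)_v$ are nonnegative and sum to $\varepsilon$. Everything after the first term is therefore bounded above by a constant.
\end{proof}

\section{Localization along the boundary strata}\label{sec:localization}

We compare $\ohat$ with forms built from the model potentials, using only the two estimates of Section~\ref{sec:plumbing}. After rescaling, the powers of the model forms concentrate on the strata.

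\subsection{Mass estimates}

Fix a smooth function $\chi\colon\R\to[0,1]$ that equals one on $(-\infty,1]$ and zero on $[2,\infty)$. For $R\ge1$, set
$$
 \chi_R=\chi(H/R),\qquad
 S_R=\mathbf 1_{\{R\le H\le2R\}}\Bigl(\frac{\dd H\wedge\dc H}{R^2}+\frac{\oref}R\Bigr).
$$
Then $\chi_R$ has compact support in $\cM_{g,n}$, and $-CS_R\le\dd\dc\chi_R\le CS_R$.

\begin{lem}\label{lem:mass}
Let $P=P_{\mathrm{sm}}+\dd\dc F\ge\oref$, where $P_{\mathrm{sm}}$ is a smooth closed $(1,1)$-form on $\bM_{g,n}$ and $F$ is smooth on $\cM_{g,n}$. Suppose that $P_{\mathrm{sm}}\le B\,\oref$ and $|F|\le B(1+H)$. Then
$$
 \int_{\cM_{g,n}}\oref^{d-j}\wedge P^j\le C\quad(0\le j\le d),
 \qquad
 \int_{\cM_{g,n}}S_R\wedge P^{d-1}\le\frac CR,
$$
where $C$ depends on $P$ only through $B$.
\end{lem}

\begin{proof}
Let $\Theta$ be a smooth closed positive form of type $(d-1,d-1)$ on $\cM_{g,n}$. Choose a smooth convex function $\eta$ that vanishes on $[3,\infty)$ and has $\eta''\ge1$ on $[1,2]$. Since $\eta(H/R)$ has compact support, Stokes' theorem gives
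$$
 \frac1{R^2}\int\eta''(H/R)\,\dd H\wedge\dc H\wedge\Theta
 =-\frac1R\int\eta'(H/R)\,\dd\dc H\wedge\Theta .
$$
The form $\dd\dc H$ is bounded by a multiple of $\oref$. Therefore
\begin{equation}\label{eq:shell}
 \int S_R\wedge\Theta\le\frac CR\int\oref\wedge\Theta .
\end{equation}

We prove the first bound by induction on $j$, the case $j=0$ being clear. Take $\Theta=\oref^{d-j}\wedge P^{j-1}$. Integration by parts gives
$$
 \int\chi_R\,P\wedge\Theta=\int\chi_R\,P_{\mathrm{sm}}\wedge\Theta+\int F\,\dd\dc\chi_R\wedge\Theta .
$$
On the support of $\chi_R$ we have $|F|\le3BR$. By \eqref{eq:shell}, the right side is at most $CB\int\oref\wedge\Theta$. Letting $R\to\infty$ completes the induction. The second bound is \eqref{eq:shell} for $\Theta=P^{d-1}$.
\end{proof}

\subsection{Comparison with the model forms}

Near a point where the functions $h_\gamma$ are indexed by the edges of $\Gamma$, write $\mathbf h=(h_\gamma)_\gamma$. For $R\ge1$, put
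$$
 f_R^\pm=R\,G_\Gamma^{\pm,\delta}(\mathbf h/R),\qquad
 f_R=f_R^-+f_R^+,\qquad
 \omega_R=\Xi+\dd\dc f_R .
$$
The model potentials agree on faces, so these are globally defined and smooth on $\cM_{g,n}$. Their dependence on $\delta$ is left out of the notation. Let $\zeta$ be as in Theorem~\ref{thm:classes}, and put $q=d-p$.

\begin{prop}\label{prop:comparison}
The form $\zeta\wedge\ohat^{\,q}$ is absolutely integrable. There is a constant $C$, independent of $\delta$ and of $T\ge1$, such that
$$
 \limsup_{R\to\infty}\left|\int\zeta\wedge\ohat^{\,q}-\int\chi_{TR}\,\zeta\wedge\omega_R^q\right|\le\frac CT .
$$
\end{prop}

\begin{proof}
All constants in this proof are independent of $R$, $T$, and $\delta$. For a smooth function $G$, with partial derivatives denoted by subscripts,
\begin{equation}\label{eq:coupling}
 \dd\dc\bigl(R\,G(\mathbf h/R)\bigr)
 =\sum_\gamma G_\gamma(\mathbf h/R)\,\dd\dc h_\gamma
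 +\frac1R\sum_{\gamma,\gamma'}G_{\gamma\gamma'}(\mathbf h/R)\,\dd h_\gamma\wedge\dc h_{\gamma'} .
\end{equation}
The functions $G_\Gamma^{\pm,\delta}$ vanish at the origin and have bounded gradients. One is convex and the other is concave. Hence
$$
 |f_R^\pm|\le CH,\qquad\dd\dc f_R^+\ge-C\,\oref,\qquad\dd\dc f_R^-\le C\,\oref .
$$
For a large constant $C_1$, define
$$
 P_R=C_1P_0-\ohat-\dd\dc f_R^-+\dd\dc f_R^+ .
$$
By the preceding inequalities and Proposition~\ref{prop:upper}, $P_R$ is at least the sum of $P_0$ and the three semipositive forms
$$
 CP_0-\ohat,\qquad C\,\oref-\dd\dc f_R^-,\qquad C\,\oref+\dd\dc f_R^+ .
$$
It follows that $P_R\ge\oref$, and that $\ohat$ and $\omega_R$ lie between $-CP_R$ and $CP_R$. Proposition~\ref{prop:asymptotics} gives $|f|\le C(1+H)$. So Lemma~\ref{lem:mass} applies to $P_R$ with a uniform $B$. Since $|\zeta\wedge\ohat^{\,q}|\le CP_R^d$, absolute integrability follows.

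A closed form of pure type is both $\partial$-closed and $\bar\partial$-closed. Integrating by parts twice, we obtain
$$
 \int\chi_{TR}\,\zeta\wedge(\ohat^{\,q}-\omega_R^q)
 =\int(f-f_R)\,\dd\dc\chi_{TR}\wedge\zeta\wedge\sum_{j=0}^{q-1}\ohat^{\,j}\wedge\omega_R^{q-1-j}.
$$
The integrand on the right is bounded in absolute value by $C|f-f_R|\,S_{TR}\wedge P_R^{d-1}$.

The function $\cE_\Gamma$ is homogeneous of degree one, so \eqref{eq:GE} gives $|f_R-\cE_\Gamma(\mathbf h)|\le CR$. By Lemma~\ref{lem:flows}(2) and Proposition~\ref{prop:asymptotics}, applied on a finite cover,
$$
 |f-f_R|\le C\bigl(R+\log(2+H)\bigr).
$$
Lemma~\ref{lem:mass} now bounds the integral by
$$
 C\,\frac{R+\log(2+2TR)}{TR},
$$
which tends to $C/T$. Finally, $\int\chi_{TR}\,\zeta\wedge\ohat^{\,q}\to\int\zeta\wedge\ohat^{\,q}$ by dominated convergence.
\end{proof}

\subsection{Contributions of the strata}

For each stable graph, define the polynomial
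$$
 \Phi_\Gamma(\mu)=\int_{\bM_\Gamma}[\zeta]\,
 \exp\Bigl(\kappa_1-\sum_ia_i^2\psi_i-\sum_e\mu_e(\psi_e+\psi'_e)\Bigr).
$$
For $y\in[0,\infty)^{E(\Gamma)}$, write $|y|=\sum_ey_e$.

\begin{prop}\label{prop:strata}
For fixed $T$ and $\delta$,
$$
 \lim_{R\to\infty}\int\chi_{TR}\,\zeta\wedge e^{\omega_R}
 =\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{[0,\infty)^{E(\Gamma)}}
 \chi\Bigl(\frac{|y|}T\Bigr)\,\Phi_\Gamma(\nabla G_\Gamma^\delta)\,\det\Hess G_\Gamma^\delta\,\dd y .
$$
\end{prop}

\begin{proof}
Insert a function $\rho$ from a partition of unity on $\bM_{g,n}$, supported in a small chart. The functions $h_\gamma$ on this chart are indexed by the edges of one graph. Let $G$ be its smoothed model potential, and let $N$ be the set of those $\gamma$ that are pinched in the chart.

By \eqref{eq:coupling}, the integrand is a finite sum of terms
$$
 R^{-j}\,F(\mathbf h/R)\bigwedge_{\gamma\in K}\dd h_\gamma\wedge\bigwedge_{\gamma\in K'}\dc h_\gamma\wedge\Upsilon,
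 \qquad|K|=|K'|=j.
$$
Here $F$ is smooth with bounded support in the closed orthant, and $\Upsilon$ is a smooth compactly supported form on the chart. Neither depends on $R$.

Use the coordinates $\ell_\gamma$ and $\arg t_\gamma$ for $\gamma\in N$. Up to smooth forms,
$$
 \dd h_\gamma=\dd\ell_\gamma,\qquad\dc h_\gamma=-\frac{\dd\arg t_\gamma}{2\pi}.
$$
In a smooth form, each occurrence of $\dd\ell_\gamma$ or $\dd\arg t_\gamma$ carries a factor $e^{-\ell_\gamma/2}$. A monomial of top degree contains both differentials for every $\gamma\in N$. It avoids such a factor only if $\gamma\in K\cap K'$ and both displayed singular parts are used. Integration in $\ell_\gamma$ then contributes $O(R)$, because $\ell_\gamma=O(R)$ on the support of $F(\mathbf h/R)$. Otherwise it contributes $O(1)$.

Consequently, a term survives in the limit only if $K=K'\subset N$ and all $2j$ singular parts are used. In such a term substitute $\ell_\gamma=Ry_\gamma$ for $\gamma\in K$. Then $\mathbf h/R\to(y_K,0)$, and $t_\gamma\to0$ for $\gamma\in K$. The coefficient of $\bigwedge_{\gamma\in K}(\dd h_\gamma\wedge\dc h_\gamma)$ in the exponential of the last sum in \eqref{eq:coupling} is $R^{-j}\det(G_{\gamma\gamma'})_{\gamma,\gamma'\in K}$. By dominated convergence, the total contribution of $K$ is
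$$
 \int_{[0,\infty)^K}\chi\Bigl(\frac{|y|}T\Bigr)\det(G_{\gamma\gamma'})_{\gamma,\gamma'\in K}
 \left(\int_{\{t_K=0\}}\rho\,\zeta\wedge
 \exp\Bigl(\Xi+\sum_{\gamma\in K}G_\gamma\,\dd\dc h_\gamma\Bigr)\right)\dd y,
$$
with the derivatives of $G$ evaluated at $(y_K,0)$. The terms with $\gamma\notin K$ are absent from the exponential by \eqref{eq:normal}. On this face, $G$ is the model potential of the graph obtained by pinching exactly the curves in $K$.

The sets $\{t_K=0\}$ are the local branches of the closed boundary strata. The normalization of the stratum of $\Gamma$ is the quotient stack $[\bM_\Gamma/\Aut\Gamma]$. Summing over $K$ and over the partition of unity therefore produces $\sum_\Gamma|\Aut\Gamma|^{-1}\int_{\bM_\Gamma}$. If $\gamma$ corresponds to the edge $e$, then $h_\gamma=-\log\|t_e\|^2$ for a smooth metric on the line bundle of that boundary branch. On $\bM_\Gamma$, the form $\dd\dc h_\gamma$ thus represents the class $-\psi_e-\psi_e'$ of the normal line bundle \cite{ACG}. The inner integrals add up to $\Phi_\Gamma(\nabla G_\Gamma^\delta)$.
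\end{proof}

\subsection{The volume and intersection numbers}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Absolute integrability is part of Proposition~\ref{prop:comparison}. Fix $T\ge\max\{1,2Md\}$. By Propositions~\ref{prop:comparison} and~\ref{prop:strata}, the integral $\int\zeta\wedge e^{\ohat}$ differs by at most $C/T$ from the sum in Proposition~\ref{prop:strata}, for every $\delta$.

As $\delta\to0$, the gradients of $G_\Gamma^\delta$ converge uniformly. Their Hessians are uniformly bounded and converge almost everywhere. We may therefore replace $G_\Gamma^\delta$ by $G_\Gamma$. A stable graph has at most $d$ edges, so $\chi(|y|/T)=1$ on $[0,2M]^{E(\Gamma)}$. Applying Proposition~\ref{prop:DH} and then letting $T\to\infty$ gives
$$
 \int_{\cM_{g,n}}\zeta\wedge e^{\ohat}
 =\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{[0,M]^{E(\Gamma)}}m_\Gamma(\theta,2\pi\sqrt\mu)\,\Phi_\Gamma(\mu)\,\dd\mu .
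$$
Multiply by $(2\pi^2)^q$ and substitute $x_e=2\pi\sqrt{\mu_e}$. Each edge absorbs one factor, through $2\pi^2\,\dd\mu_e=x_e\,\dd x_e$. Only degree $q-|E(\Gamma)|$ of the exponential contributes to $\Phi_\Gamma$, so the remaining factors multiply its exponent by $2\pi^2$. Since $m_\Gamma$ vanishes when some $x_e\ge2\pi\sqrt M$, this is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Take $\zeta=1$ in Theorem~\ref{thm:classes}. The class $\kappa_1$ pulls back to the sum of the corresponding classes on the factors of $\bM_\Gamma$. By \eqref{eq:mirzakhani}, the inner integral is $\prod_vV_{g_v,n_v}(\ii\theta_v,\ii x_v)$. Hence $\int\omega_\theta^d/d!$ converges absolutely and equals $\cW_{g,n}(\theta)$.

By Proposition~\ref{prop:signature}, $\omega_\theta^d$ vanishes identically if some angle lies in $2\pi\Z$. Otherwise the signature is $(d-k,k)$, and $(-1)^k\omega_\theta^d$ is positive everywhere. This proves \eqref{eq:volume} and the remaining assertions.
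\end{proof}

\section{Exact computations}\label{sec:examples}

We derive the two corollaries and evaluate \eqref{eq:W} in the first cases. The vanishing at multiples of $2\pi$ gives an independent check on signs and constants.

\subsection{Piecewise polynomiality}

\begin{proof}[Proof of Corollary~\ref{cor:piecewise}]
Restrict each integral in \eqref{eq:W} to the cube $0\le x_e\le\sum_i\theta_i$, and expand $m_\Gamma$ as a sum over $K$. Each term is the integral of a polynomial over a polytope. The inequalities defining this polytope have fixed integral linear parts, and their constant terms are integral linear forms in $\theta$ and $\pi$. The inequalities with $\partial U=\emptyset$ hold throughout $\Delta_{g,n}$, and all the others have nonzero linear part.

Such an integral is continuous in $\theta$, and it is a polynomial on each region where the combinatorial type of the polytope is constant. The polynomial $V_{g_v,n_v}$ has rational coefficients and is homogeneous of degree $2(3g_v-3+n_v)$ in its arguments and $\pi$. Each edge adds two to the degree, for a total of $2d$. Finally, $\Vol_{g,n}=|\cW_{g,n}|$, and the sign in \eqref{eq:volume} changes only along the hyperplanes $\theta_i\in2\pi\Z$.
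\end{proof}

\subsection{One cone point}

\begin{proof}[Proof of Corollary~\ref{cor:onepoint}]
Since $\theta\le4\pi$ and $g\ge2$, the inequality $A(U)<0$ is possible only if $U$ is a single trivalent vertex of genus zero carrying the leg. The other two half-edges at this vertex belong to distinct edges $e_1,e_2$. A set $K$ fails to be feasible exactly when it contains both edges and $x_{e_1}+x_{e_2}<\theta-2\pi$.

If $\Gamma$ has an edge that does not affect feasibility, then $m_\Gamma=0$. Apart from the graph without edges, only graphs with $E(\Gamma)=\{e_1,e_2\}$ remain. Their weight is $-1$ on the triangle $x_{e_1}+x_{e_2}<\theta-2\pi$ and zero elsewhere. The rest of such a graph is one vertex of type $(g-1,2)$, or two vertices of types $(h,1)$ and $(g-h,1)$. Automorphisms and the ordering of the two sides account for the factor $1/2$.

The stated expression is therefore $-\cW_{g,1}(\theta)$. We have $k=1$ for $2\pi\le\theta<4\pi$, and both sides vanish at $4\pi$ by Theorem~\ref{thm:volume}.
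\end{proof}

In genus two, Mirzakhani's polynomials are
\begin{align*}
 V_{1,2}(L_1,L_2)&=\frac{(4\pi^2+L_1^2+L_2^2)(12\pi^2+L_1^2+L_2^2)}{192},\\
 V_{2,1}(L)&=\frac{(4\pi^2+L^2)(12\pi^2+L^2)(6960\pi^4+384\pi^2L^2+5L^4)}{2211840}.
\end{align*}
Thus $V_{2,1}(4\pi\ii)=131\pi^8/2880$. At $\theta=4\pi$, the integral term in Corollary~\ref{cor:onepoint} is
$$
 32\pi^8\Bigl(\frac{37}{26880}+\frac{29}{645120}\Bigr)=\frac{131\pi^8}{2880},
$$
where the two fractions come from the nonseparating and separating graphs. The difference is zero, as Theorem~\ref{thm:volume} requires. In this example the entire correction to $V_{2,1}(\ii\theta)$ comes from strata of codimension two.

\subsection{Genera zero and one}

For $(g,n)=(0,4)$, at most one vertex of a graph with one edge has negative area. With $r_+=\max\{r,0\}$, formula \eqref{eq:W} becomes
$$
 \cW_{0,4}(\theta)=2\pi^2-\frac12\sum_i\theta_i^2+\frac12\sum_{i<j}(\theta_i+\theta_j-2\pi)_+^2 .
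$$
If $\theta_4>2\pi$, exactly the three pairs containing the index $4$ contribute. The form $\omega_\theta$ is then negative definite, and
$$
 \Vol_{0,4}(\theta)=(\theta_4-2\pi)\Bigl(4\pi-\sum_i\theta_i\Bigr).
$$

For $(g,n)=(1,2)$ and $\theta_2>2\pi$, two graphs with edges contribute. One has a rational vertex carrying both legs. The other has two rational vertices joined by two edges. We obtain
$$
 \cW_{1,2}(\theta)=V_{1,2}(\ii\theta_1,\ii\theta_2)
 +\int_0^{\theta_1+\theta_2-2\pi}V_{1,1}(\ii x)\,x\,\dd x-\frac{(\theta_2-2\pi)^4}{48}.
$$
Here the signature is $(1,1)$. In terms of $a_i=\theta_i/2\pi$, the volume factors as
$$
 \Vol_{1,2}(\theta)=\frac{\pi^4}3\,(a_2-1)(2-a_1-a_2)\bigl(1-a_1^2-(a_2-1)^2\bigr).
$$

\end{document}
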